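\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\disk}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{On Limb Sizes and Trivial Fibers\\ of Mandelbrot and Multibrot Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We show that in every Multibrot set, a sublimb at internal angle $p/q$ of a hyperbolic component of period $n$ has diameter at most $Cn^2/q$, where $C$ depends only on the degree. Moreover, a parameter has trivial fiber as soon as it lies in infinitely many sublimbs with $q\ge Cn^2$. This gives local connectivity at a new class of infinitely renormalizable parameters, with no condition on the numerators or on the other levels of renormalization. The previous criterion of this kind, due to Levin in degree two, requires numerators that are exponentially large in $n$.

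Both results come from a theorem on multipliers: the parametrization of a hyperbolic component of period $n$ by its multiplier continues analytically to multipliers of modulus less than $e^{\kappa/n}$, including across the root.
\end{abstract}

\section{Introduction}

Fix a degree $d\ge2$ and write $f_c(z)=z^d+c$. The parameters $c$ with connected Julia set form the \emph{Multibrot set} $\M_d$; the Mandelbrot set is $\M_2$. It is a long-standing conjecture that these sets are locally connected. Schleicher \cite{S1} recast the problem in terms of \emph{fibers}, the pieces into which $\M_d$ is cut by rational parameter rays. A fiber is \emph{trivial} if it is a single point, and $\M_d$ is locally connected at every such point. He proved that fibers are trivial at Misiurewicz points and on the closures of hyperbolic components. By work of Yoccoz \cite{HY} for $d=2$ and of Avila, Kahn, Lyubich and Shen \cite{AKLS} for all $d$, only infinitely renormalizable parameters remain in question.

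The result for hyperbolic components implies that the sublimbs of one fixed component become small as their denominators grow. An infinitely renormalizable parameter lies in sublimbs of infinitely many different components, so one needs to know how the rate depends on the period. We show that the dependence is polynomial. There are constants $\kappa,C>0$, depending only on $d$, with the following properties.
\begin{itemize}
\item \emph{The multiplier of cycles of period $n$ has no critical value $\lambda$ with $0<|\lambda|<e^{\kappa/n}$} (Theorem~\ref{ThmExtension}).
\item \emph{Every $p/q$-sublimb of a hyperbolic component of period $n$ has diameter at most $Cn^2/q$} (Theorem~\ref{ThmLimbs}).
\item \emph{Every parameter which lies in infinitely many sublimbs with $q\ge Cn^2$ has trivial fiber} (Theorem~\ref{ThmFibers}).
\end{itemize}

The closest earlier work is by Levin, for $d=2$. The plan of continuing the inverse multiplier map beyond the unit disk and then applying the Yoccoz inequality is his. He obtained the bound $O(4^n/p)$ for the size of sublimbs \cite{Le1}. For infinitely renormalizable parameters with periods $n_k$ and rotation numbers $p_k/q_k\in(-1/2,1/2]$, he proved local connectivity when $\limsup n_k^{-1}\log|p_k|>0$ \cite{Le2}. Theorem~\ref{ThmFibers} contains this result: it replaces exponential by quadratic growth, ignores the numerators, and holds in every degree.

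Cheraghi and Shishikura \cite{CS} treat quadratic polynomials whose renormalizations are all of satellite type, with rotation numbers of high type subject to a growth condition. Neither their class of parameters nor ours contains the other. Kapiamba \cite{Kap} found sharp limb sizes when the continued fractions and the chains of satellites have bounded length. A different line of work obtains local connectivity from a priori bounds, under conditions on all deep levels of renormalization. It is due to Lyubich \cite{Ly}, Kahn \cite{Ka}, Dudko and Lyubich \cite{DL}, Kahn, Kapiamba and Lyubich \cite{KKL}, Cheraghi \cite{Ch} and others. Dudko's survey \cite{Du} names unbounded satellite combinatorics as one of the main open cases. We settle a part of that case; what remains is stated at the end of Section~\ref{SecFibers}.

Section~\ref{SecMultibrot} collects the known facts that we use. The main estimate is in Section~\ref{SecRays}. It says that close to a periodic parameter ray, a cycle that visits the characteristic sector cannot be nearly indifferent, apart from one explicit exception. In Section~\ref{SecBoundary}, periodic ray pairs then serve as barriers which keep different hyperbolic components of the same period apart, and this gives the continuation. Sections~\ref{SecLimbs} and \ref{SecFibers} contain the consequences for sublimbs and for fibers.

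\section{Multibrot Sets}
\label{SecMultibrot}

Periods are always exact periods. The letter $C$ denotes positive constants that depend only on $d$.

Let $G=G_c$ be the Green function of $f=f_c$, so that $G\circ f=dG$. We call $G(z)$ the \emph{potential} of $z$. If $c\notin\M_d$, put $g=G(c)>0$. On $\{G>g/d\}$, the logarithm of the B\"ottcher map is a conformal coordinate $\zeta=G+2\pi i\theta$, where $\theta\in\mathbb R/\mathbb Z$ is the external angle. The potential and the angle of the critical value are coordinates on $\C-\M_d$, and \emph{parameter rays} are the curves of constant angle.

Two points of $\M_d$ are \emph{separated} if they lie on different sides of a separation line. Such a line consists of two rational parameter rays which either land together or are joined through a hyperbolic component. The \emph{fiber} of $c$ consists of the points of $\M_d$ that are not separated from $c$. If it equals $\{c\}$, then $\M_d$ is locally connected at $c$ \cite[Proposition~3.5]{S1}.

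Every parameter ray of period $n$ lands at the root or at a co-root of a hyperbolic component of period $n$. If a component $V$ has period $M\ge2$, then exactly two periodic rays land at its root, and both have period $M$. We call them \emph{the rays of $V$}. The open region which they cut off from the origin is the \emph{wake} $U(V)$; it contains $V$. For the component of period one we put $U(V)=\C$. Any two wakes are nested or disjoint.

The multiplier is a proper map of degree $d-1$ from any hyperbolic component to the unit disk $\disk$. Let $W$ have period $m$, and let $p/q$ be a reduced fraction with $q\ge2$. Each point of $\partial W$ with multiplier $e^{2\pi ip/q}$ is the root of a component $V$ of period $mq$, a \emph{$p/q$-satellite} of $W$. We call $U(V)$ a \emph{$p/q$-subwake} of $W$, and $U(V)\cap\M_d$ a \emph{$p/q$-sublimb}.

The following facts go back to Douady and Hubbard. See Milnor \cite{Mi1} for $d=2$, and Eberlein, Mukherjee and Schleicher \cite{EMS} together with \cite[Sections~2 and 4]{S1} for all degrees.

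\begin{theorem}[Wakes and Dynamic Rays]\label{ThmWakes}\leavevmode
\begin{enumerate}
\item Let $\theta$ be periodic. If $c$ is not in the closure of any of the parameter rays at angles $d^j\theta$, then the dynamic ray at angle $\theta$ lands at a repelling periodic point, which depends holomorphically on $c$.

\item Let $V$ have period $M\ge2$, and let $\phi_-<\phi_+$ be the angles of its rays. For $c\in U(V)$, the dynamic rays at angles $d^j\phi_\pm$ avoid the critical point, land, and move continuously with $c$. Those at angles $\phi_\pm$ land together at a repelling point $y(c)$ of period dividing $M$. They bound an open sector $S(c)$, the \emph{characteristic sector}, which corresponds to the angles in $(\phi_-,\phi_+)$. It contains $c$, does not contain $0$, and meets none of the rays at angles $d^j\phi_\pm$. The orbit portrait, that is, the landing pattern of these rays, determines $V$.

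\item Suppose also that $V$ is a $p/q$-satellite of a component $W$ of period $m$. Then $y(c)$ has period $m$. At each point of its cycle $q$ rays land, and $f^m$ permutes them with rotation number $p/q$. Near the root of $V$, this cycle and the attracting cycle in $W$ are both the holomorphic continuation of the parabolic cycle.

In a punctured neighborhood of the root there is exactly one cycle $O_V(c)$ of period $M$ close to the parabolic cycle. It depends holomorphically on $c$, and its multiplier tends to $1$ at the root. For $c\in V$ it is the attracting cycle, and for $c\in W$ the rays at angles $\phi_\pm$ land on it.

\item Every point of $\M_d\cap U(W)$ lies in $\ovl W$ or in a subwake of $W$. Every periodic parameter ray in $U(W)$ whose period differs from that of $W$ lies in the closure of a subwake. The closure of a sublimb consists of the sublimb and its root, and it is connected.
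\end{enumerate}
\end{theorem}

All cycles are repelling outside $\M_d$. Hence $O_V$ continues along both rays of $V$, and we keep the notation $O_V$ for this continuation.

Let $W$ have period $n\ge2$. Among the components of period less than $n$ whose wakes contain $W$, the one with the smallest wake is the \emph{predecessor} of $W$. It is the last component before $W$ in the internal address of $W$. Lau and Schleicher proved that a hyperbolic component is determined by its angled internal address \cite[Theorem~9.2]{LS}; see also \cite[Corollary~7.7]{S1}, and \cite{S2} for $d=2$. We use their result in the following form.

\begin{theorem}[Components with a Common Predecessor]\label{ThmAddress}
Two different hyperbolic components with the same period and the same predecessor lie in different subwakes of that predecessor.
\end{theorem}

The next bound is also well known, and the proof is short.

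\begin{lemma}[Periods in a Subwake]\label{LemDenominator}
If a $p/q$-subwake of a component of period $m$ contains a component of period $n>m$, then $mq<3n$.
\end{lemma}

\begin{proof}
Let $c$ be the center of the component of period $n$. Its Hubbard tree connects $0$ to $c$, so it passes through the point $y(c)$ of the subwake. The tree is forward invariant, and $f^m$ permutes the $q$ local sectors at $y(c)$ transitively. Thus the tree has at least $q$ branches at each of the $m$ points of this cycle, and so it has at least $m(q-2)+2$ endpoints. All endpoints are on the critical orbit. Therefore $mq\le n+2m-2<3n$.
\end{proof}

Finally, we need the inequality of Pommerenke, Levin and Yoccoz \cite{HY}, applied to the polynomial $f_c^n$.

\begin{theorem}[Yoccoz Inequality]\label{ThmYoccoz}
Let $c\in\M_d$, and let $\lambda$ be the multiplier of a repelling cycle of period $n$ whose rays have rotation number $p/q$. Then some value of $\log\lambda$ lies in the closed disk of radius $(n\log d)/q$ which is contained in $\{\re\ge0\}$ and touches the imaginary axis at $2\pi ip/q$.
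\end{theorem}

\section{Multipliers Near Periodic Parameter Rays}
\label{SecRays}

In this section we bound multipliers from below for parameters outside $\M_d$. Far from $\M_d$ this is easy.

\begin{lemma}[Multipliers and Potential]\label{LemPotential}
If $c\notin\M_d$ has potential $g$, then every cycle of $f_c$ satisfies $\log|\lambda|\ge g/2$.
\end{lemma}

\begin{proof}
Let $z$ have period $n$. The Jordan domain $\Delta=\{G<g\}$ contains no critical value of $f^n$, so there is a branch $T$ of $f^{-n}$ on $\Delta$ which fixes $z$. The annulus $\{g/d<G<g\}$ has modulus at least $g/4\pi$ and separates $T(\Delta)$ from $\partial\Delta$. The conformal radii of $\Delta$ and $T(\Delta)$ at $z$ have ratio $|\lambda|$, so the claim follows from Gr\"otzsch's inequality.
\end{proof}

To get a bound that survives as $g\to0$, we use a standard computation from potential theory.

\begin{lemma}[Comparison of Harmonic Measures]\label{LemHarmonic}
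Let $D'\subset D$ be bounded simply connected domains containing a point $z$. Let $r',r$ be their conformal radii at $z$, and let $\omega',\omega$ be their harmonic measures at $z$. Then every Lipschitz function $v\colon\C\to\mathbb R$ with compact support satisfies
\[
\Big|\int v\,d\omega-\int v\,d\omega'\Big|^2\le\frac1{2\pi}\,\log\frac r{r'}\,\int_\C|\nabla v|^2 .
\]
\end{lemma}

\begin{proof}
Let $u,u'$ be the Green functions of $D,D'$ with pole $z$, extended by zero. We have
\[
\int v\,d\omega=v(z)-\frac1{2\pi}\int\nabla v\cdot\nabla u .
\]
Indeed, this formula is conformally invariant, and in $\disk$ it is the fundamental theorem of calculus along radii. The same formula holds for $\omega'$ and $u'$.

Outside a disk of radius $\delta$ around $z$, Green's formula shows that $|\nabla u|^2$ has integral $2\pi\log(r/\delta)+o(1)$, while $|\nabla u'|^2$ and $\nabla u\cdot\nabla u'$ both have integral $2\pi\log(r'/\delta)+o(1)$. Hence $\int|\nabla(u-u')|^2=2\pi\log(r/r')$. Now subtract the two formulas and apply the Cauchy--Schwarz inequality.
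\end{proof}

For the rest of this section, fix a hyperbolic component $V$ of period $M\ge2$ with angles $\phi_-<\phi_+$. We consider parameters $c$ with potential $g$ and angle $\phi_-+\eta$, where
\begin{equation}\label{EqNear}
0<g<1,\qquad 0<\eta<g\,d^{-M}.
\end{equation}
Different angles of period $M$ are more than $d^{-M}$ apart, so $c\in U(V)$. By complex conjugation, everything below applies equally to the angles $\phi_+-\eta$.

For $j\ge0$, let $\sigma_j$ be the equipotential arc at potential $d^jg$ which covers the angles from $d^j\phi_-$ to $d^j\phi_-+d^j\eta$. It joins the ray at angle $d^j\phi_-$ to the point $f^j(c)$. Let $\Gamma$ be the union of the closures of the rays at angles $d^j\phi_\pm$, the arcs $\sigma_j$, and the set $\{G\ge1\}$. Then $\Gamma$ is closed, $f(\Gamma)\subset\Gamma$, and $c\in\Gamma$. Put
\[
D=S(c)-\Gamma .
\]
Those $\sigma_j$ that have potential less than $1$ have angular length less than $d^{-M}$. Such an arc meets $S(c)$ only if $M$ divides $j$, and then it does not reach the ray at angle $\phi_+$. So $D$ is the Jordan domain $S(c)\cap\{G<1\}$ with finitely many disjoint slits. The slits are attached to the ray at angle $\phi_-$, at the potentials $g,d^Mg,d^{2M}g,\dots$ below $1$.

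In particular, $D$ is a simply connected component of $\C-\Gamma$, and all inverse branches of all iterates of $f$ are defined on $D$. The image of a branch of $f^{-k}$ is a component of $f^{-k}(\C-\Gamma)$, and these open sets decrease with $k$. This gives the following nesting property.
\begin{itemize}
\item[(N)] If $k\le l$ and the images of $D$ under a branch of $f^{-k}$ and a branch of $f^{-l}$ intersect, then the first image contains the second.
\end{itemize}

Two branches of $f^{-M}$ slide a part of $\partial D$ along itself.

The map $f^M$ sends the curve $\partial S(c)$ homeomorphically onto itself, preserves both of its rays, and has no critical point on it. So $f^M$ has a local inverse along this curve, which preserves its two sides. Consider the subarc formed by the ray at angle $\phi_+$ below potential $1$, the point $y(c)$, and the ray at angle $\phi_-$ below potential $g$. No slit is attached to it. Let $h_1$ be the branch of $f^{-M}$ on $D$ which agrees with the local inverse along this subarc.

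If $g<d^{-M}$, let $h_2$ be the branch of $f^{-M}$ on $D$ which is given on the connected set $D\cap\{G>d^Mg\}$ by
\[
\zeta\longmapsto 2\pi i\phi_-+d^{-M}(\zeta-2\pi i\phi_-).
\]
Above potential $d^Mg$, it moves the ray at angle $\phi_-$ along itself and sends each slit onto the next lower one.

By (N), both branches map $D$ into $D$. Neither is the identity, so each has at most one fixed point in $D$. In fact $h_1$ has none, because its iterates take points near $y(c)$ towards $y(c)\in\partial D$.

Now let $z\in S(c)$ be a periodic point of period $n$ and multiplier $\lambda$. Then $z\in D$. Let $T\colon D\to D$ be the branch of $f^{-n}$ that fixes $z$, and let $\omega$ be the harmonic measure of $D$ at $z$. We fix $\eps=10^{-5}$. The first step is to show that if $|\lambda|$ is close to $1$, then $\omega$ is spread over many different potentials.

\begin{lemma}[Spreading of Harmonic Measure]\label{LemSpread}
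There is a constant $\kappa\in(0,1/8]$, depending only on $d$, with the following property. If $\log|\lambda|<\kappa/n$, then
\[
\omega\{\log G\in J\}\le\eps
\]
for every compact interval $J$ of length at most $7n\log d$.
\end{lemma}

\begin{proof}
On the basin of infinity, consider the metric $\rho$ with density $|\nabla G|/G$. It satisfies $f^*\rho=\rho$, and $\log G$ is $1$-Lipschitz for it. In the coordinate $\zeta$ it is the hyperbolic metric $|d\zeta|/\re\zeta$. Put $s=1/(4d)$.

\emph{Balls of radius $s$ have bounded area.} Let $0<G(x)\le1$, and choose $j\ge0$ with $1\le G(f^j(x))<d$. The $\rho$-ball $B$ of radius $s$ around $f^j(x)$ lies in $\{G>1/2\}$, where $\zeta$ is defined. In this coordinate it is a round disk of Euclidean radius less than $\pi$. So $B$ is simply connected and has $\rho$-area at most $C$.

The ball of radius $s$ around $x$ lies in one component $B'$ of $f^{-j}(B)$. Since $e^{2s}<d$, the ranges of $G$ on the disks $B',f(B'),\dots,f^{j-1}(B')$ are disjoint. At most one of these disks contains the critical point. Hence $f^j\colon B'\to B$ has degree at most $d$, and $B'$ has $\rho$-area at most $C$.

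\emph{A test function.} Let $A=\partial D\cap\{\log G\in J\}$; we may assume that $A$ is not empty. It consists of at most two ray segments, the slits attached to them, and possibly the arc of $\partial D$ at potential $1$. Each ray segment has $\rho$-length at most $7n\log d$. There are at most $Cn$ slits, and each slit, like the top arc, has $\rho$-length at most $2\pi$. So $A$ has at most two components and total length at most $Cn$. It can therefore be covered by $Cn$ balls of radius $s/2$ with centers in $A$.

Put $v=\max\{0,\,1-(2/s)\dist_\rho(\cdot,A)\}$ on the basin of infinity, and $v=0$ elsewhere. This is a Lipschitz function which vanishes outside the concentric balls of radius $s$. Hence
\[
\int|\nabla v|^2\le Cn .
\]
Moreover, $v=1$ on $A$, and $v=0$ unless $\log G$ lies in the $1$-neighborhood $J^+$ of $J$.

\emph{Comparison.} Let $b\ge1$. The domain $T^b(D)$ has conformal radius $|\lambda|^{-b}$ times that of $D$. The map $f^{bn}$ sends it conformally onto $D$, fixes $z$, and adds $bn\log d$ to $\log G$. Lemma~\ref{LemHarmonic} therefore gives
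\[
\omega\{\log G\in J\}\le\omega\{\log G\in J^++bn\log d\}+\sqrt{Cnb\log|\lambda|}.
\]
Let $N=2/\eps$. The interval $J^+$ has length less than $10n\log d$, so its translates for $b=11,22,\dots,11N$ are disjoint. For one of these values of $b$, the first term on the right is at most $\eps/2$. The second term is at most $\sqrt{11CN\kappa}$, which is at most $\eps/2$ if $\kappa$ is small enough.
\end{proof}

From now on, $\kappa$ is this constant. The second step is a version of the periodicity lemma of Fine and Wilf \cite{FW}, with inverse branches in place of words.

\begin{lemma}[Overlapping Branches Commute]\label{LemCommute}
Let $h\colon D\to D$ be a branch of $f^{-M}$. Let $a,b$ be integers with $(a-1)M\ge n$ and $(b-1)n\ge M$. If $h^a(D)$ meets $T^b(D)$, then $h(z)=z$.
\end{lemma}

\begin{proof}
Let $w$ be a common point. It lies in both $h^{a-1}(D)$ and $T(D)$, so $h^{a-1}(D)\subset T(D)$ by (N). Hence $w\in h(T(D))$. In the same way $T^{b-1}(D)\subset h(D)$, and $w\in T(h(D))$.

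Thus $h\circ T$ and $T\circ h$ are branches of $f^{-(M+n)}$ on $D$ whose images intersect, so they are equal. It follows that $T$ fixes $h(z)$. The only fixed point of $T$ is $z$.
\end{proof}

We combine the two steps in the manner of the Margulis lemma for discrete groups: two maps which nearly preserve the same part of $D$ are forced to commute.

\begin{theorem}[Nearly Indifferent Points in the Characteristic Sector]\label{ThmSector}
Let $c$ satisfy \eqref{EqNear}, and let $z\in S(c)$ have period $n$ and multiplier $\lambda$. If $M\le3n$ and $\log|\lambda|<\kappa/n$, then $g<d^{-M}$ and $z$ is the fixed point of $h_2$. In particular, $n$ divides $M$.
\end{theorem}

\begin{proof}
Put $a=\lceil n/M\rceil+1$. Then $(a-1)M\ge n$ and $aM<n+2M\le7n$.

Let $\chi\colon\disk\to D$ be a conformal map with $\chi(0)=z$. It extends continuously to the unit circle and carries normalized arc length to $\omega$. Let $I_1$ be the arc of the circle which corresponds to the subarc of $\partial D$ used to define $h_1$. Let $I_2$ be the arc, possibly empty, which corresponds to the ray at angle $\phi_-$ with its slits, in the range $d^{aM}g<G<1$.

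On the rest of the circle, $G\circ\chi$ equals $1$ or lies in $[g,d^{aM}g]$. By Lemma~\ref{LemSpread}, this rest has measure at most $2\eps$. So one of the arcs $I_i$ has measure at least $1/3$. Put $h=h_i$. If $i=2$, then $I_2$ is not empty, so $g<d^{-M}$ and $h_2$ is defined.

Consider $H=\chi^{-1}\circ h^a\circ\chi\colon\disk\to\disk$, and let $\xi\in I_i$. By the construction of $h$, the map $H$ has a limit $\xi'$ at $\xi$, which lies on the circle. One gets $\chi(\xi')$ by moving $\chi(\xi)$ along its ray, or to a lower slit, so that the potential is divided by $d^{aM}$. If $\chi(\xi)=y(c)$, then $\xi'=\xi$. Otherwise, on the arc between $\xi$ and $\xi'$, the function $\log G\circ\chi$ stays in an interval of length $aM\log d$. Lemma~\ref{LemSpread} gives $|\xi'-\xi|\le2\pi\eps$.

The holomorphic function $H(w)-w$ is thus bounded by $2$ in $\disk$, and by $2\pi\eps$ on at least a third of the circle. The logarithm of its modulus is subharmonic, so
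\[
|H(0)|\le(2\pi\eps)^{1/3}\,2^{2/3}<1/8 .
\]

On the other hand, $\chi^{-1}\circ T^4\circ\chi$ is univalent and fixes $0$. Its derivative there has modulus $|\lambda|^{-4}>e^{-4\kappa}>1/2$. By Koebe's theorem, its image contains the disk of radius $1/8$, and so it contains $H(0)$. This says that $h^a(z)\in T^4(D)$.

Lemma~\ref{LemCommute} with $b=4$ now gives $h(z)=z$. Since $h_1$ has no fixed point, $h=h_2$.
\end{proof}

\section{Boundaries of Hyperbolic Components}
\label{SecBoundary}

Fix a period $n$. Outside a finite set of parameters, the pairs $(c,O)$ with $O$ a cycle of period $n$ of $f_c$ form a finite covering of the parameter plane. Filling in the punctures gives a Riemann surface $X_n$ and a finite branched covering $\pi\colon X_n\to\C$. By continuity, every point of $X_n$ still carries a finite set $O$. If points of the cycle have collided, then $O$ is parabolic.

The functions
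\[
\mu=d^{\,n/(d-1)}\prod_{z\in O}z
\qquad\text{and}\qquad
\lambda=\mu^{d-1}
\]
extend holomorphically to $X_n$, and $\lambda$ is the multiplier. Wherever $\lambda\ne1$, the set $O$ is a cycle of period $n$ and $\pi$ is a local isomorphism. We identify the hyperbolic components of period $n$ with the components of $\{|\lambda|<1\}\subset X_n$. On each of them $\lambda$ has degree $d-1$, so $\mu$ maps it conformally onto $\disk$. By Lemma~\ref{LemPotential}, the map $\mu\colon X_n\to\C$ is proper.

For a hyperbolic component $W$ of period $n$, let $K(W)$ be the connected component of
\[
\{|\lambda|<e^{\kappa/n}\}\subset X_n
\]
that contains $W$. We will show that $K(W)$ contains no other hyperbolic component.

\begin{definition}[Admissible Components]
A hyperbolic component $V$ of period $M\ge2$ is \emph{admissible} (for the period $n$) if $M<n$, or if $M\le3n$ and $V$ is a satellite of a component of period less than $n$. For admissible $V$, with characteristic sector $S(c)$, we put
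\[
X(V)=\{(c,O)\in X_n:\ c\in U(V)\text{ and }O\cap S(c)\ne\emptyset\}.
\]
\end{definition}

In both cases the point $y(c)$ is repelling and has period less than $n$, so it never belongs to $O$. It is the only point of the Julia set on $\partial S(c)$. Hence $X(V)$ is open and closed in $\pi^{-1}(U(V))$. It contains every hyperbolic component of period $n$ in $U(V)$, because at the center the cycle passes through $c\in S(c)$.

\begin{proposition}[Periodic Rays as Barriers]\label{PropBarrier}
Let $V$ be admissible. Suppose that $(c_*,O_*)$ lies in the closure of $X(V)$, that $c_*$ is on one of the rays of $V$, and that $O_*$ has multiplier of modulus less than $e^{\kappa/n}$. Then $V$ is a satellite of period $n$, and $O_*=O_V(c_*)$.
\end{proposition}

\begin{proof}
We may assume that $c_*$ has angle $\phi_-$. By Lemma~\ref{LemPotential}, its potential is less than $2\kappa<1$. Let $O(c)$ be the continuation of $O_*$ to a small rectangle around $c_*$ in the coordinates of potential and angle. The half of this rectangle that lies in $U(V)$ is connected, so $O(c)$ meets $S(c)$ throughout that half.

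Theorem~\ref{ThmSector} applies at parameters of this half that are close to $c_*$. They therefore belong to the simply connected set
\[
P=\{0<g<d^{-M},\ 0<\eta<g\,d^{-M}\}\subset U(V)-\M_d ,
\]
and at such a parameter some point $z\in O(c)$ is fixed by $h_2$. In particular $n$ divides $M$. Since $V$ is admissible, it is a satellite.

Continue $z=z(c)$ holomorphically over $P$. It stays in $S(c)$, and hence in $D$. The point $h_2(z(c))$ depends continuously on $c$: it is obtained by lifting a path in $D$ from $\{G>d^Mg\}$ to $z(c)$, and such a path remains in $D$ for nearby parameters. Both $z(c)$ and $h_2(z(c))$ are preimages of $z(c)$ under $f^M$. These preimages never collide, since the Julia set does not contain the critical point. So $h_2(z(c))=z(c)$ on all of $P$.

Now consider $O_V$. The root of $V$ has arbitrarily small neighborhoods whose intersection with $U(V)$ is connected. In such an intersection $O_V(c)$ meets $S(c)$, since it does so in $V$ and cannot pass through $y(c)$. The multiplier of $O_V$ tends to $1$ at the root. Hence Theorem~\ref{ThmSector}, with $M$ in place of $n$, applies to $O_V(c)$ at points of $P$ close to the end of the ray. There the unique fixed point of $h_2$ belongs to $O_V(c)$.

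So $z(c)\in O_V(c)$ at these points, and $n=M$. By analytic continuation, the two cycles agree along the whole ray.
\end{proof}

\begin{corollary}[Confinement to a Wake]\label{CorConfine}
Let $V$ be admissible and of period different from $n$. If a hyperbolic component $W$ of period $n$ lies in $U(V)$, then $\pi(K(W))\subset U(V)$.
\end{corollary}

\begin{proof}
Remove from $K(W)$ the finitely many points over the root of $V$. The rest is connected. Its intersection with $X(V)$ is open and not empty, and it is closed by Proposition~\ref{PropBarrier}. Therefore $\pi(K(W))\subset\ovl{U(V)}$. Since $\pi$ is an open map, the claim follows.
\end{proof}

This corollary does not distinguish between two satellites of the same component that have equal periods. For them we follow the cycle across the root.

\begin{lemma}[Satellite Components]\label{LemSatellite}
Let $W$ be a satellite of period $n$. Then every hyperbolic component in $K(W)$ lies in the wake of $W$.
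\end{lemma}

\begin{proof}
Let $W$ be a satellite of $W'$, of period $m<n$, and let $\theta$ be the angle of one of the rays of $W$. We have $\pi(K(W))\subset U(W')$; this is Corollary~\ref{CorConfine} if $m\ge2$, and it is trivial if $m=1$.

By Theorem~\ref{ThmWakes}(4), each parameter ray in $U(W')$ at an angle $d^j\theta$ lies in the closure of a subwake of $W'$. Let $V_1,\dots,V_k$ be the satellites of $W'$, other than $W$, whose closed wakes contain such a ray.

No angle $d^j\theta$ belongs to a ray of $V_i$ itself. Otherwise $V_i$ and $W$ would have the same orbit portrait, namely the partition of the orbit of $\theta$ into orbits under multiplication by $d^m$. So the open wake $U(V_i)$ contains a ray of period $n$, together with its landing point, and hence it contains a component of period $n$. By Lemma~\ref{LemDenominator}, each $V_i$ is admissible. So is $W$.

Let $\Omega$ be the connected open set obtained from $U(W')$ by removing the closures of $U(W)$ and of all $U(V_i)$. By Theorem~\ref{ThmWakes}(1), the dynamic ray at angle $\theta$ lands on a repelling cycle $Z(c)$ for $c\in\Omega$, and also for $c$ in a neighborhood of each $\partial U(V_i)$. By Theorem~\ref{ThmWakes}(3), $Z=O_W$ at the points of $W'$ near the root of $W$. So $Z$ has period $n$, and it is the continuation of $O_W$ to the outer side of both rays of $W$. On the inner side, the continuation of $O_W$ lies in $X(W)$, since it does so near the root. Therefore the set
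\[
Y=X(W)\ \cup\ \{(c,O_W(c)):c\text{ on a ray of }W\}\ \cup\ \{(c,Z(c)):c\in\Omega\}
\]
is open in $X_n$.

Let $K^*$ be $K(W)$ without the finitely many points over the roots of $W$ and of the $V_i$. We claim that $Y\cap K^*$ is closed in $K^*$. Let $(c,O)\in K^*$ be a limit of points of $Y$. Since $c\in U(W')$, there are three cases.

\emph{The parameter $c$ is in $U(W)$ or in $\Omega$.} Over each of these sets $Y$ is closed, so $(c,O)\in Y$.

\emph{The parameter $c$ is on a ray of $W$.} Then $O=O_W(c)$. For limits from $X(W)$ this is Proposition~\ref{PropBarrier}, and for the other two parts of $Y$ it holds by continuity. Again $(c,O)\in Y$.

\emph{The parameter $c$ is on a ray of some $V_i$.} Then $O=Z(c)$. For nearby parameters in $U(V_i)$, some dynamic ray at an angle $d^j\theta$ lies in the characteristic sector of $V_i$. Its landing point has period $n$, so it is not the vertex of that sector and must lie inside. Hence $(c,O)$ is in the closure of $X(V_i)$. Proposition~\ref{PropBarrier} gives $Z=O_{V_i}$ at $c$, and so along the entire ray. But at the root of $V_i$ the cycle $Z$ is repelling, while the multiplier of $O_{V_i}$ tends to $1$. So this case does not occur.

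The claim is proved. Since $K^*$ is connected and meets $Y$, it is contained in $Y$. All cycles in $Y-X(W)$ are repelling, so every hyperbolic component in $K(W)$ lies in $X(W)$.
\end{proof}

For $d=2$, Levin \cite{Le1,Le2} continued the inverse multiplier map to a domain larger than the unit disk, using inequalities for the derivative of the multiplier. Critical values of the multiplier have been computed for low periods by Belova and Gorbovickis \cite{BG}. We obtain the continuation by counting the degree of a proper map.

\begin{theorem}[Continuation Beyond the Boundary]\label{ThmExtension}
For every hyperbolic component $W$ of period $n$, the function $\mu$ maps $K(W)$ conformally onto the disk $\{|\mu|^{d-1}<e^{\kappa/n}\}$. Consequently, the inverse of $\mu\colon W\to\disk$ extends to a holomorphic map $\psi_W$ from this disk to the parameter plane, and $\lambda\colon X_n\to\C$ has no critical value with $0<|\lambda|<e^{\kappa/n}$.
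\end{theorem}

\begin{proof}
Every component of $\{|\lambda|<e^{\kappa/n}\}$ is mapped properly onto the disk by $\mu$. The degree is the number of preimages of a point of $\disk$, which is the number of hyperbolic components it contains. So all the claims follow if this number is always one. For $n=1$ there is only one hyperbolic component, so let $n\ge2$.

Suppose that $K(W)=K(\widetilde W)$ with $W\ne\widetilde W$. By Corollary~\ref{CorConfine}, the wake of a component of period less than $n$ contains either both of $W$ and $\widetilde W$ or neither. So they have the same predecessor $W'$. Let $V$ be the satellite of $W'$ whose wake contains $W$. By Theorem~\ref{ThmAddress}, $\widetilde W$ is not in $U(V)$. By Lemma~\ref{LemDenominator}, $V$ is admissible.

If the period of $V$ differs from $n$, this contradicts Corollary~\ref{CorConfine}. If $V$ has period $n$, then its predecessor is also $W'$, and Theorem~\ref{ThmAddress} gives $V=W$. This contradicts Lemma~\ref{LemSatellite}.
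\end{proof}

\section{Sublimbs of Hyperbolic Components}
\label{SecLimbs}

The Yoccoz inequality bounds the multiplier on a sublimb. Theorem~\ref{ThmExtension} turns this into a bound in the parameter plane. Put
\[
C_0=\frac{4\log d}{\kappa}.
\]
For a hyperbolic component $W$ of period $n$, define
\[
\Psi_W(\xi)=\psi_W\big(e^{\xi/(d-1)}\big)\qquad\text{for }\re\xi<\kappa/n .
\]
The parameter $\Psi_W(\xi)$ has a cycle of multiplier $e^\xi$, and it lies in $W$ when $\re\xi<0$. By Lemma~\ref{LemPotential}, all the maps $\Psi_W$ take their values in the bounded set $\{c:G_c(c)\le1\}$.

\begin{lemma}[Derivative of the Continuation]\label{LemDerivative}
There is a sequence $\delta_n\to0$, depending only on $d$, such that
\[
|\Psi_W'(\xi)|\le\delta_n\,n\qquad\text{for }0\le\re\xi\le\kappa/(2n)
\]
and every hyperbolic component $W$ of period $n$.
\end{lemma}

\begin{proof}
Cauchy's estimate gives $|\Psi_W'|\le Cn$ on this strip. If the lemma fails, then there are components $W_k$ of strictly increasing periods $n_k$, and points $\xi_k=x_k+it_k$ in the corresponding strips, such that $|\Psi_{W_k}'(\xi_k)|/n_k$ is bounded away from zero.

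The maps
\[
w\longmapsto\Psi_{W_k}(it_k+w/n_k)
\]
are uniformly bounded on $\{\re w<\kappa\}$. Their derivatives at the points $n_kx_k\in[0,\kappa/2]$ are bounded away from zero, so a subsequence converges to a non-constant map. By Hurwitz's theorem, the images of the left half plane along this subsequence eventually have a common point. These images lie in the pairwise disjoint components $W_k$, which is a contradiction.
\end{proof}

\begin{theorem}[Size of Sublimbs]\label{ThmLimbs}
Let $L$ be a $p/q$-sublimb of a hyperbolic component of period $n$ in $\M_d$. Then
\[
\diam L\le C\,\frac{n^2}{q}.
\]
If $q\ge C_0n^2$, then more precisely $\diam L\le2\delta_n(\log d)\,n^2/q$, with $\delta_n\to0$ as in Lemma~\ref{LemDerivative}.
\end{theorem}

\begin{proof}
For $q<C_0n^2$, the first claim holds because $\M_d$ is bounded. So assume $q\ge C_0n^2$, and put $R=(n\log d)/q$. Then $2R\le\kappa/(2n)$.

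Let $W$ be the component. By Theorem~\ref{ThmWakes}(3), the cycle of the point $y(c)$ of the subwake has period $n$ and rotation number $p/q$. It defines a continuous map from $\ovl L$ to $X_n$, which sends the root of $L$ to a point of $\partial W$. The image of this map is connected. By Theorem~\ref{ThmYoccoz}, it lies in $\{|\lambda|\le e^{2R}\}$. Hence it lies in $K(W)$, and $c=\psi_W(\mu)$ for every $c\in\ovl L$, where $\mu$ is evaluated at this cycle.

Theorem~\ref{ThmYoccoz} places $\lambda$ in the exponential image of a disk of radius $R$. Since $R<1$, the corresponding values of $\mu$ form $d-1$ disjoint compact sets, and by connectedness only one of them is used. Therefore $\ovl L\subset\Psi_W(\Delta)$ for a closed disk $\Delta$ of radius $R$ in the strip $0\le\re\xi\le2R$. Lemma~\ref{LemDerivative} gives $\diam L\le2R\,\delta_n n$. This is the second claim, and it implies the first because the sequence $\delta_n$ is bounded.
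\end{proof}

\section{Fibers and Combinatorics}
\label{SecFibers}

We can now prove the criterion for triviality of fibers.

\begin{theorem}[Large Denominators Give Trivial Fibers]\label{ThmFibers}
Let $c\in\M_d$. Suppose that there are infinitely many hyperbolic components $W_k$, of periods $n_k$, such that $c$ lies in a $p_k/q_k$-sublimb of $W_k$ with
\[
q_k\ge C_0\,n_k^2 .
\]
Then the fiber of $c$ is trivial. In particular, $\M_d$ is locally connected at $c$.
\end{theorem}

\begin{proof}
Let $L_k$ be these sublimbs. The ray pair bounding the subwake of $L_k$ separates $c$ from every point of $\M_d-\ovl{L_k}$. So the fiber of $c$ is contained in every $\ovl{L_k}$. There are only finitely many components of each period, so $n_k\to\infty$. Theorem~\ref{ThmLimbs} gives
\[
\diam L_k\le\frac{2\delta_{n_k}\log d}{C_0}\longrightarrow0 . \qedhere
\]
\end{proof}

The theorem imposes nothing on the position of $c$ within the sublimbs, or on the components between $W_k$ and $W_{k+1}$. Renormalizations of primitive and of satellite type may therefore be mixed in any way. For chains of satellites it reads as follows.

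\begin{corollary}[Satellite Cascades]
Let $W_0,W_1,\dots$ be hyperbolic components such that $W_{k+1}$ is a $p_k/q_k$-satellite of $W_k$. If
\[
\limsup_{k\to\infty}\frac{q_k}{(q_0q_1\cdots q_{k-1})^2}=\infty ,
\]
then the limbs $U(W_k)\cap\M_d$ shrink to a single point, and its fiber is trivial.
\end{corollary}

\begin{proof}
The closure of each limb is contained in the previous limb, so the intersection is not empty. The period of $W_k$ is $n_0q_0\cdots q_{k-1}$, where $n_0$ is the period of $W_0$. Now apply Theorems~\ref{ThmLimbs} and \ref{ThmFibers}.
\end{proof}

For example, one may take $q_k=2^{4^k}$ with arbitrary odd numerators, since then $q_0\cdots q_{k-1}<q_k^{1/3}$. These sequences fail the condition of \cite{Le2}. If the fractions $p_k/q_k$ stay close to $1/2$, say, then they are not of high type, so \cite{CS} does not apply either.

The criterion can also be read off from the internal address $1=n_0\to n_1\to n_2\to\cdots$ of a parameter $c$ \cite{LS}. Here $n_k$ is the period of a component $W_k$, and $W_{k+1}$ has the least period among the components whose wakes contain $c$ and are strictly smaller than $U(W_k)$.

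\begin{corollary}[Internal Addresses of Non-Trivial Fibers]
If $c\in\M_d$ has an infinite internal address and a non-trivial fiber, then $n_{k+1}<C_0\,n_k^3$ for all large $k$.
\end{corollary}

\begin{proof}
The parameter $c$ lies in a subwake of $W_k$, with some denominator $q_k$. This subwake is the wake of a satellite of period $n_kq_k$, so $n_{k+1}\le n_kq_k$. By Theorem~\ref{ThmFibers}, $q_k<C_0n_k^2$ for all large $k$.
\end{proof}

\begin{remark}
One would like to prove that a fiber is trivial whenever the denominators $q_k$ are unbounded. This would follow from a bound on sublimbs that is independent of $n$ and tends to zero as $q\to\infty$. We do not prove either statement. Our argument loses one factor $n$ in the Yoccoz inequality and another in the energy of the test function in Lemma~\ref{LemSpread}. Both estimates use only the basin of infinity along a period of a ray, and removing the loss appears to require a priori bounds for the geometry of the renormalizations.

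For the same reason, we do not recover the cascades with rotation numbers $1/q_k$ and $q_{k+1}=q_k^2$ that are treated in \cite{CS}. The dependence on $q$ in Theorem~\ref{ThmLimbs} is that of the Yoccoz inequality, so Milnor's question \cite{Mi2} whether $1/q$ can be replaced by $1/q^2$ is not addressed here.
\end{remark}

\end{document}
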